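\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\F{\mathcal F}
\def\LL{{\bf L}}

\title[Multiplicity one in higher dimensions]{Morse index and multiplicity one for a dense set of metrics in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In ambient dimensions three to seven, the min-max widths of a generic metric are areas of minimal hypersurfaces of multiplicity one, with Morse index bounded by the number of parameters. The proofs rely on the bumpy metrics theorem, which is not available for singular hypersurfaces in general.

We prove, with no upper bound on the dimension, that for a $C^\infty$-dense set of metrics a given $k$-parameter width is the area of a two-sided minimal hypersurface with multiplicity one, optimal regularity and index at most $k$. There is no curvature assumption, and the conclusion covers stable components as well as unstable ones.
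\end{abstract}

\maketitle

\section{Introduction}

The min-max theory of Almgren \cite{almgren} and Pitts \cite{pitts}, together with the regularity theory of Schoen and Simon \cite{schoen-simon}, expresses the width of a family of hypersurfaces in $M^{n+1}$ as the mass of a stationary integral varifold. The support of this varifold is a minimal hypersurface, but its components carry integer multiplicities.

Marques and Neves \cite{mn-index} proved, for $3\le n+1\le 7$, that the support can be chosen with Morse index at most the number of parameters. They conjectured that for generic metrics its two-sided unstable components have multiplicity one, and verified this for one parameter. In these dimensions more is now known. After the work of Chodosh and Mantoulidis \cite{chodosh-mantoulidis} on three-manifolds, Zhou \cite{zhou} showed that for a bumpy metric each element $\omega_k$ of the volume spectrum is attained with all components two-sided and of multiplicity one. The index can then be taken equal to $k$ \cite{mn-lower}. A recent proof through the Allen--Cahn equation is in \cite{llwwww}. Some restriction on the metric is necessary, by the examples of Wang and Zhou \cite{wang-zhou}.

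When $n+1\ge 8$ the hypersurface may be singular. The index bound remains true, by Li \cite{li} and by Dey \cite{dey}, the latter using results of Gaspar \cite{gaspar} and Hiesmayr \cite{hiesmayr}. Less is known about multiplicity. Li \cite{li} showed that components of multiplicity at least three can be taken stable, and Bellettini \cite{bellettini} obtained multiplicity one for one parameter and positive Ricci curvature. In dimension eight, Li and Wang \cite{li-wang} proved that minimal hypersurfaces are generically smooth and nondegenerate, and used this to extend generic properties of min-max hypersurfaces to that dimension. For $n+1\ge9$, none of these results excludes multiplicity on a stable component. The natural extension of Zhou's theorem is the following.
\medskip

{\bf Multiplicity One Conjecture in all dimensions:} {\it For a generic metric on $M^{n+1}$, $n+1\ge3$, every $\omega_k$ is the area, without multiplicities, of a two-sided minimal hypersurface with optimal regularity and index at most $k$.}
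\medskip

In this paper we prove that, for each $k$, this conclusion holds on a dense set of metrics.

We turn to the precise statements. Let $M^{n+1}$ be closed and connected, and let $\mathcal Z_n(M;{\bf F};\Z_2)$ be the space of mod $2$ boundaries with the ${\bf F}$-metric. Let $X$ be a finite connected simplicial complex of dimension $k$, and let $\Pi$ consist of the continuous maps $X\to\mathcal Z_n(M;{\bf F};\Z_2)$ that are homotopic in the flat topology to a given one. Its {\it width} in a metric $g$ is
$$\LL(\Pi,g)=\inf_{\Phi\in\Pi}\sup_{x\in X}{\bf M}_g(\Phi(x)).$$
We always assume that it is positive. A {\it minimal boundary} is a closed minimal hypersurface, smooth and embedded outside a set of dimension at most $n-7$, that is the boundary of a set of finite perimeter. Its regular part is two-sided, and its area is always counted with multiplicity one.

\subsection{Theorem}\label{theorem1}{\em Let $n+1\ge6$ and let $g$ be a smooth metric on $M$. Every $C^\infty$ neighborhood of $g$ contains a smooth metric $g'$, conformal to $g$, that admits a minimal boundary $\Sigma$ with
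\begin{itemize}
\item ${\rm area}_{g'}(\Sigma)=\LL(\Pi,g')$,
\item ${\rm index}(\Sigma)\le k$.
\end{itemize}
The same holds with $\omega_k(M,\cdot)$ in place of $\LL(\Pi,\cdot)$.}
\medskip

Together with \cite{zhou}, this gives the statement about $\omega_k$ announced above in every dimension $n+1\ge3$. The main step is an approximation theorem valid at every metric.

\subsection{Theorem}\label{theorem2}{\em Let $n+1\ge4$ and let $g$ be a smooth metric on $M$. There are smooth metrics $g_i$, conformal to $g$ and converging smoothly to $g$, and minimal boundaries $\Sigma_i$ in $(M,g_i)$ such that
\begin{itemize}
\item ${\rm area}_{g_i}(\Sigma_i)\le\LL(\Pi,g_i)$ and ${\rm area}_{g_i}(\Sigma_i)\to\LL(\Pi,g)$,
\item ${\rm index}(\Sigma_i)\le k$.
\end{itemize}
The same holds with $\omega_k(M,\cdot)$ in place of $\LL(\Pi,\cdot)$.}
\medskip

Where a bumpy metrics theorem is available, Theorem \ref{theorem2} implies the generic statement. We record this for comparison with \cite{zhou} and \cite{li-wang}.

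\subsection{Corollary}\label{corollary1}{\em Let $4\le n+1\le8$. For a residual set of smooth metrics $g$, every positive width $\LL(\Pi,g)$ with $k$ parameters, and every $\omega_k(M,g)$, is the area of a minimal boundary of index at most $k$.}

\subsection{Remark} Theorem \ref{theorem1} falls short of the conjecture when $n+1\ge9$. The dense set depends on $\Pi$ or $k$, and we do not prove that it is residual. Also, the theorem identifies the width with the area of $\Sigma$; it does not assert that $\Sigma$ is a limit of slices of a min-max sequence.

\subsection{The method} Suppose that the slices of a sweepout lie, in the $L^2$ sense, within distance $w$ of a hypersurface whose area is definitely smaller than their mass. We show that sheets can then be cancelled, continuously in any number of parameters, while the mass rises along the way by at most $w^\beta$, for any $\beta<n$. A conformal factor that grows quadratically away from the hypersurface charges $w^2$, and so pays for the cancellation.

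The hypersurface is not known in advance. We therefore apply min-max to the infimum of the area over a convex set of conformal metrics. Its critical points are minimal for one of these metrics and obey the index bound. If they always had multiplicity, we could remove their possible supports one neighborhood at a time until none were left. This gives Theorem \ref{theorem2}.

For Theorem \ref{theorem1} we move to a metric at which the width is touched from above, to second order, by a function whose derivative is a measure $\nu$. If $\nu$ is supported in the limit of the $\Sigma_i$, cancellation shows that this limit has multiplicity one. If not, we lower the width to the area of $\Sigma_i$ without changing the metric near $\Sigma_i$.

Several ingredients come from earlier work. Perturbing the area functional to obtain multiplicity one is Zhou's strategy \cite{zhou}, although he uses prescribed mean curvature. Weighing the cost of a neck against a quadratic term is the idea of the catenoid estimate of Ketover, Marques and Neves \cite{kmn}, and it also appears in \cite{bellettini, wang-zhou}. Combining local deformations over a parameter space goes back to Pitts \cite{pitts}. We differentiate widths as Marques, Neves and Song do in \cite{mns}, and the choice of touching point is a version of the smooth variational principle of Borwein and Preiss \cite{borwein-preiss}. All deformations are carried out in Guaraco's Allen--Cahn formulation \cite{guaraco}.

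Section \ref{notation} fixes notation and recalls the compactness theorem. Section \ref{minmax} develops min-max theory for a convex set of metrics. Section \ref{deformations} contains the Deformation Theorem, and Section \ref{multiplicity} the proofs of the results stated above. Two auxiliary results are left to the Appendix.

\section{Basic notation}\label{notation}

We assume $n\ge3$. Distances, measures and norms refer to a smooth background metric $g$ unless we say otherwise. We write $d_Z$ for the distance to a set $Z$, and $C^m$ for the H\"older space when $m$ is not an integer. We set $g_\varphi=e^{2\varphi}g$. The symbol $\LL(\varphi)$ stands throughout for $\LL(\Pi,g_\varphi)$, or throughout for $\omega_k(M,g_\varphi)$. In both cases
\begin{equation}\label{lipschitz}
|\log\LL(\varphi)-\log\LL(\psi)|\le n\|\varphi-\psi\|_{C^0}.
\end{equation}

\subsection{Definition} A {\it minimal hypersurface} is a nonempty compact set $\Sigma$ of finite area that is the closure of its embedded regular part, has a singular set of dimension at most $n-7$, and whose multiplicity one varifold $|\Sigma|$ is stationary. Its {\it index} is that of the regular part, for compactly supported normal vector fields. It is a {\it minimal boundary} if it agrees $\HH^n$-almost everywhere with the reduced boundary of a set of finite perimeter.
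\medskip

The next statement is the compactness theorem of Schoen and Simon \cite{schoen-simon}, which allows the metric to vary, applied away from at most $k$ points as in \cite{sharp, dey-compactness}.

\subsection{Compactness Theorem}\label{compactness}{\em Let $\varphi_i\to\varphi$ in $C^4$, and let $\Sigma_i$ be $g_{\varphi_i}$-minimal hypersurfaces with bounded area and index at most $k$. Along a subsequence, $|\Sigma_i|$ converges to a $g_\varphi$-stationary integral varifold $V$, and $\Sigma_i$ converges in Hausdorff distance to $\Sigma={\rm spt}\,V$. The set $\Sigma$ is a $g_\varphi$-minimal hypersurface of index at most $k$.}
\medskip

If $V=|\Sigma|$, Allard's theorem \cite{allard} shows that near each regular point of $\Sigma$ the $\Sigma_i$ are single graphs converging in $C^1$. In that case $\Sigma$ is a minimal boundary if the $\Sigma_i$ are, because the enclosed sets occupy exactly one side of each graph.

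\subsection{Lemma}\label{gap}{\em There is $a_0=a_0(M,g)>0$ with the following property. Let $\|\varphi\|_{C^2}\le1$, and let $V$ be a $g_\varphi$-stationary integral varifold whose support is a $g_\varphi$-minimal hypersurface $\Sigma$. Then either $V=|\Sigma|$, or the $g$-mass of $V$ is at least $\HH^n(\Sigma)+a_0$.}

\begin{proof}
The difference $V-|\Sigma|$ is an integral varifold that is stationary for $g_\varphi$, so its mean curvature in $g$ is uniformly bounded. If it is nonzero, the monotonicity formula bounds its mass from below.
\end{proof}

\subsection{Definition}\label{flat} A family $\mathcal O$ of nonempty compact sets is {\it uniformly flat outside} $N\subset M$ if the following holds for every $\delta>0$ and all sufficiently small $\rho>0$. For each $Z\in\mathcal O$ and $p\in Z\setminus N$ there is a $C^1$ embedding $\Psi:[-\rho,\rho]^n\times[-\rho,\rho]\to M$ with $\Psi(0)=p$ and
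$$e^{-2\delta}g_{\rm eucl}\le\Psi^*g\le e^{2\delta}g_{\rm eucl},\qquad \Psi(y,0)\in Z,\qquad d_Z(\Psi(y,z))\ge|z|/2.$$

\subsection{Wells}\label{wells} A {\it cylinder} $U$ is a smooth coordinate chart $(y,z)$ onto a neighborhood of $\overline B{}^n_4\times[-4,4]$. We write $U(j)=B^n_j\times(-j,j)$. Fix the countable family $U_1,U_2,\dots$ of cylinders obtained by composing the charts of a finite atlas with rational affine maps. Fix smooth functions $\chi_\alpha\ge0$ supported in $U_\alpha(2)$ and equal to one on $U_\alpha(1)$.

Suppose that the graph of $v:B^n_3\to\R$ in $U_\alpha$ is $g_\varphi$-minimal and that $|v|+|Dv|\le1$. The minimal surface equation involves only first derivatives of $\varphi$. Hence the interior De Giorgi--Nash and Schauder estimates give, for every non-integer $m>2$,
\begin{equation}\label{schauder}
\|\varphi\|_{C^m}\le R\quad\Longrightarrow\quad\|v\|_{C^{m+1}(B_2^n)}+\|\chi_\alpha(z-v(y))^2\|_{C^{m+1}}\le C(\alpha,m,R).
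\end{equation}

Let $\Sigma$ be a minimal hypersurface and $N$ an open set containing its singular set. Cover $M\setminus N$ by finitely many sets $U_\alpha(1)$, $\alpha\in I\cup I'$, such that:
\begin{itemize}
\item for $\alpha\in I$, $\Sigma\cap U_\alpha(4)$ is a graph over $B_4^n$ with $|v|+|Dv|\le1/2$;
\item for $\alpha\in I'$, $\Sigma$ is disjoint from $U_\alpha(4)$.
\end{itemize}
We say that a compact set $Z$ is {\it parallel to} $\Sigma$ if it misses $U_\alpha(3)$ for $\alpha\in I'$, and if for $\alpha\in I$ the set $Z\cap U_\alpha(3)$ is the graph of a function $v_\alpha$ on $B_3^n$ with $|v_\alpha|+|Dv_\alpha|\le1$. Its {\it well} is
$$f_Z=C_0\Big(\sum_{\alpha\in I}\chi_\alpha\,(z-v_\alpha(y))^2+\sum_{\alpha\in I'}\chi_\alpha\Big).$$
We take $C_0$ large, depending only on $g$ and the cover, so that
\begin{equation}\label{well}
f_Z\ge0,\qquad f_Z=0\ \text{ on }Z,\qquad f_Z\ge d_Z^2\ \text{ on }M\setminus N.
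\end{equation}
A family of sets parallel to $\Sigma$ whose functions $v_\alpha$ are bounded in $C^2(B_2^n)$ is uniformly flat outside $N$.

\section{Min-max theory for a convex set of metrics}\label{minmax}

Let $W$ be a smooth even function that equals $\frac9{32}(1-t^2)^2$ on $[-2,2]$, has $W'>0$ on $(1,\infty)$, and is a quadratic polynomial for large $t$. Then $\int_{-1}^1\sqrt{2W}=1$. The Allen--Cahn energy of $u\in H^1(M)$ in the metric $g_\varphi$ is
$$E_\e(u,\varphi)=\int_M\Big(e^{(n-1)\varphi}\,\frac\e2|\nabla u|^2+e^{(n+1)\varphi}\,\frac{W(u)}\e\Big)dv_g .$$
We denote by $\mu_u=(\frac\e2|\nabla u|^2+W(u)/\e)\,dv_g$ the energy measure in $g$. The energy is convex and nondecreasing in $\varphi$, and
\begin{equation}\label{monotone}
E_\e(u,\varphi+f)\ge E_\e(u,\varphi)+\int f\,d\mu_u\qquad\text{if }f\ge0,\ \|\varphi\|_{C^0}\le\frac1{4n}.
\end{equation}

\subsection{Definition} The class $\Pi$ determines a double cover $\tilde X\to X$, given by the two regions that each cycle bounds. A {\it sweepout} is a continuous map $x\mapsto u_x$ from $\tilde X$ to $H^1(M)\setminus\{0\}$ that is odd under the deck transformation. For $\omega_k$ we allow all double covers of finite $k$-dimensional complexes whose class in $H^1(X;\Z_2)$ has nonzero $k$-th power. For a nonempty precompact set $\K\subset C^0(M)$ we put
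$$c_\e(\K)=\inf_{\text{sweepouts}}\ \sup_{x}\ \inf_{\varphi\in\K}E_\e(u_x,\varphi).$$

We use two known theorems. The first is due to Guaraco, Gaspar--Guaraco and Dey \cite{guaraco, gaspar-guaraco}, \cite[Theorems 1.1 and 1.2]{dey}. For the reduction of $\omega_k$ to $k$-dimensional complexes see \cite[Section 1]{mn-index}.

\subsection{Comparison Theorem}\label{comparison}{\em If $\varphi$ is smooth, then $c_\e(\{\varphi\})\to\LL(\varphi)$ as $\e\to0$.}
\medskip

The second combines \cite{hutchinson-tonegawa, tonegawa-wick, wick, guaraco, gaspar}.

\subsection{Convergence Theorem}\label{convergence}{\em Let $\psi_i\to\psi$ smoothly and $\e_i\to0$. Let $u_i$ be critical points of $E_{\e_i}(\cdot,\psi_i)$ of index at most $k$, whose energies converge to a positive number. Along a subsequence, their energy measures in $g_{\psi_i}$ converge to the weight $\|V\|$ of a stationary integral varifold $V$ in $(M,g_\psi)$ such that:
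\begin{itemize}
\item ${\rm spt}\,V$ is a minimal hypersurface of index at most $k$;
\item the set where $V$ has odd density agrees almost everywhere with the reduced boundary of a set of finite perimeter.
\end{itemize}}
\medskip

We call such a $V$ a {\it limit interface} in $g_\psi$. If it has multiplicity one, its support is a minimal boundary.

\subsection{Remark} The references state Theorem \ref{convergence} for a fixed metric; for converging metrics compare \cite{mantoulidis}. The proofs are the same. The monotonicity formula, the discrepancy bound and the stability inequality hold with constants that depend on finitely many derivatives of the metric. Integrality, parity and the absence of classical singularities are proved after a blow-up, in which the metrics already vary and tend to the Euclidean one. The first and second inner variations pass to the limit because their coefficients converge uniformly. Finally, \cite{wick} is applied only to $V$, in the limit metric.

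\subsection{Definition} The function $\log c_\e$ is $(n+1)$-Lipschitz for the Hausdorff distance on compact subsets of $C^0(M)$, and these form a separable space. We can therefore fix a sequence $\e\to0$ along which
$$L(\K)=\lim c_\e(\K)$$
exists for every $\K$. From now on $\e$ belongs to this sequence. The function $\log L$ is again $(n+1)$-Lipschitz, and
\begin{equation}\label{below}
L(\K)\le L(\{\varphi\})=\LL(\varphi)\qquad\text{for every smooth }\varphi\in\K.
\end{equation}

\subsection{Min-max Theorem}\label{minmax.theorem}{\em Let $\K$ and $\F$ be convex hulls of finitely many smooth functions, those of $\F$ being nonnegative, and let $0<s_1<s_2$. There are $s\in[s_1,s_2]$, $\psi\in\K+s\F$ and a limit interface $V$ in $g_\psi$ such that $\|V\|(M)=L(\K+s\F)$ and
$$(n+1)\int f\,d\|V\|\ \ge\ \frac{L(\K+s_2\F)-L(\K+s_1\F)}{s_2-s_1}\qquad\text{for all }f\in\F.$$}

\begin{proof}
Parametrize $\K$ and $\F$ affinely by standard simplices, $\lambda\mapsto\varphi_\lambda$ and $\lambda'\mapsto f_{\lambda'}$. Fix $\Lambda>L(\K+s_2\F)+2$. Fix $\e$ so small that $c_\e(\K+s_2\F)<\Lambda-2$, and that the zero function has energy greater than $\Lambda+2$ in all the metrics involved. Write $E=E_\e$ and $E'(u,\psi)[f]=\frac d{dt}E(u,\psi+tf)|_{t=0}$.

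Because $W''$ is bounded, $E$ is $C^2$ on $H^1$ and its Hessian in $u$ is Fredholm of index zero. Because $W$ grows quadratically, bounded energy implies bounded $H^1$ norm. This gives the usual compactness property: if $u_j$ has bounded energy, $\psi_j$ converges and $D_uE(u_j,\psi_j)$ converges, then $u_j$ has a convergent subsequence.
\medskip

\noindent{\bf Step 1: smoothing the infimum.} Let $H(\lambda)=\sum_j\lambda_j\log\lambda_j$. For small $\tau>0$ set
$$J_s(u)=\min_{\lambda,\lambda'}\big\{E(u,\varphi_\lambda+sf_{\lambda'})+\tau H(\lambda)+\tau H(\lambda')\big\}.$$
The expression in braces has positive definite Hessian in $(\lambda,\lambda')$, and its minimum is interior. By the implicit function theorem the minimizer is a $C^1$ function of $(u,s)$. With $\psi=\varphi_\lambda+sf_{\lambda'}$ evaluated at the minimizer, we have
$$DJ_s(u)=D_uE(u,\psi),\qquad\partial_sJ_s(u)=E'(u,\psi)[f_{\lambda'}].$$
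In particular $J$ is $C^2$. Up to a constant, $E(\cdot,\psi)$ touches $J_s$ from above at $u$. Thus
\begin{equation}\label{hessians}
D^2J_s(u)\le D_u^2E(u,\psi),
\end{equation}
and the difference has finite rank. Since $H$ is convex and bounded, the first order condition in $\lambda'$ gives
\begin{equation}\label{optimal}
\partial_sJ_s(u)\le E'(u,\psi)[f]+C\tau/s_1\qquad\text{for all }f\in\F.
\end{equation}

\noindent{\bf Step 2: nondegeneracy.} The pairs $(u,s)$ with $s\in[s_1,s_2]$, $DJ_s(u)=0$ and $J_s(u)\le\Lambda$ form a compact set $K$, on which $u\ne0$. For $e_1,\dots,e_m\in H^1$ and $\xi\in\R^m$ consider the even functional
$$J_{s,\xi}(u)=J_s(u)+\sum_j\xi_j\cos\langle u,e_j\rangle_{H^1}.$$
It satisfies the Palais--Smale condition. If $u\neq 0$ and $v\ne0$, there is $e$ with $\langle v,e\rangle\sin\langle u,e\rangle\ne0$. So we can choose the $e_j$ to make $(u,\xi)\mapsto DJ_{s,\xi}(u)$ a submersion at each point of $K\times\{0\}$.

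For $\xi$ near zero and $s\in(s_1,s_2)$, the triples $(u,s,\xi)$ with $u$ critical and $J_{s,\xi}(u)<\Lambda$ then form a $C^1$ manifold of dimension $m+1$. Apply Sard's theorem to its projection to $(s,\xi)$, and then Fubini's theorem. We obtain arbitrarily small $\xi$ such that, for almost every $s$, all critical points of $J_{s,\xi}$ below the level $\Lambda$ are nondegenerate.
\medskip

\noindent{\bf Step 3: the derivative of the min-max value.} Fix such a $\xi$, and let $c(s)<\Lambda-1$ be the min-max value of $J_{s,\xi}$ over sweepouts. It is Lipschitz in $s$. Hence there is a nondegenerate value $s\in(s_1,s_2)$ at which $c$ is differentiable and
$$c'(s)\ge\frac{c(s_2)-c(s_1)}{s_2-s_1}.$$
For $s'$ near $s$, the critical points below the level $\Lambda-1/2$ lie on finitely many nondegenerate $C^1$ branches, each of constant index.

For each such $s'$ some branch of index at most $k$ is at the level $c(s')$. Indeed, otherwise the sublevel set just above $c(s')$ in $(H^1\setminus\{0\})/\pm$ would be obtained, up to homotopy, from the one just below by attaching cells of dimension greater than $k$. A map from a $k$-complex could then be pushed below $c(s')$, and the homotopy lifts to the double cover.

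One branch $u(\cdot)$ serves for a sequence $s'\to s$. It follows that $J_{s,\xi}(u(s))=c(s)$ and $(\partial_sJ_s)(u(s))=c'(s)$.
\medskip

\noindent{\bf Step 4: limits.} Let $\xi\to0$ and then $\tau\to0$, using compactness, the lower semicontinuity of the index, \eqref{hessians} and \eqref{optimal}. We obtain $s\in[s_1,s_2]$, $\psi\in\K+s\F$ and a critical point $u$ of $E_\e(\cdot,\psi)$ of index at most $k$ and energy $c_\e(\K+s\F)$, such that
$$E'(u,\psi)[f]\ge\frac{c_\e(\K+s_2\F)-c_\e(\K+s_1\F)}{s_2-s_1}\qquad\text{for all }f\in\F.$$
The left side is at most $n+1$ times the integral of $f$ against the energy measure of $u$ in $g_\psi$. The functions $\psi$ stay in a compact finite-dimensional family. We conclude by letting $\e\to0$ and applying Theorem \ref{convergence}.
\end{proof}

\section{Deformation theorem}\label{deformations}

The result of this section lowers the energy of all slices that are concentrated near a hypersurface of too small an area. The slices are not assumed to be close to critical points.

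\subsection{Deformation Theorem}\label{deformation}{\em Given $\Lambda\ge a>0$, there is $\delta\in(0,\frac1{4n})$, and for every compact set $S$ with $\HH^{n-2}(S)=0$ there is an open set $N\supset S$, with the following property.

Let $\mathcal O$ be uniformly flat outside $N$ and let $2<\beta<n$. Let $w>0$ be sufficiently small, and let $\e$ be sufficiently small depending on $w$. For every sweepout $u$ with $\mu_{u_x}(M)\le\Lambda$ for all $x$, there is a sweepout $u'$ with the same domain such that, whenever $\|\varphi\|_{C^2}\le\delta$:
\begin{itemize}
\item[(i)] $E_\e(u'_x,\varphi)\le E_\e(u_x,\varphi)+w^\beta$ for all $x$;
\item[(ii)] $E_\e(u'_x,\varphi)\le E_\e(u_x,\varphi)-w^{3/2}$ if there is $Z\in\mathcal O$ with
\begin{equation}\label{excess}
\mu_{u_x}(M)\ge\HH^n(Z)+a\qquad\text{and}\qquad\int_{M\setminus N}d_Z^2\,d\mu_{u_x}\le w^2.
\end{equation}
\end{itemize}}

\begin{proof}
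Put $\theta=a/(16\Lambda)$ and choose $\delta$ with $e^{(n+3)\delta}\le1+\theta/4$. Choose $\beta/n<\gamma<\gamma'<1$ and set $r=w^\gamma$, $h=w^{\gamma'}$. As $w\to0$ we have
$$w\ll h\ll r,\qquad r^n\ll w^\beta.$$
Constants $C,c,C_1,C_2$ will be independent of $w$, of $\e$ and of the sweepout. We write $o(1)$ for a quantity that is uniformly as small as we wish if $w$ is small and $\e$ is small depending on $w$. Truncation lowers every energy measure, and the estimates below are applied to truncated functions. To be precise, let $\bar u_x$ be $u_x$ truncated to $[-1,1]$. Then $\mu_{\bar u_x}\le\mu_{u_x}$, and
\begin{equation}\label{truncate}
E_\e(\bar u_x,\varphi)\le E_\e(u_x,\varphi)-\tfrac12\big(\mu_{u_x}(M)-\mu_{\bar u_x}(M)\big).
\end{equation}

\subsection{First construction:} We begin with the slices that have much energy near $S$.

\subsection{Lemma}\label{singular}{\em For every $\eta>0$ there are an open set $N'\supset S$, a smooth vector field $Y$ with flow $F_t$, and a constant $C$, such that for all $\e$, all $u\in H^1$, $0\le t\le1$ and $\|\varphi\|_{C^2}\le1$,
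$$E_\e(u\circ F_t^{-1},\varphi)\le E_\e(u,\varphi)-t\mu_u(N')+(\eta t+Ct^2)\mu_u(M).$$}

\begin{proof}
Change variables by $F_t$. The second derivative of the energy in $t$ is at most $C(Y)\mu_u(M)$. At $t=0$, the derivative of each of the two terms of the energy density is at most that term multiplied by
$$\kappa(Y)=\max\Big\{{\rm div}\,Y,\ \max_{|e|=1}\big({\rm div}\,Y-2\langle\nabla_eY,e\rangle\big)\Big\}+(n+1)|Y|.$$
The function $\kappa$ is subadditive and positively homogeneous in $Y$.

Let $d$ be the distance to a point $p$, let $\zeta(d)=(1+d^2/\rho^2)^{-(n-2)/2}$, and let $Y=-\zeta\,d\,\nabla d$ near $p$. Then
$$\nabla Y=-\zeta\,({\rm Id}+O(d^2))+b\,\nabla d\otimes\nabla d,\qquad 0\le b=-d\,\zeta'\le(n-2)\zeta.$$
Therefore $\kappa(Y)\le-\zeta+Cd\,\zeta\le-\zeta/2$ on $\{d\le d_0\}$, where $d_0=d_0(M,g)$. Cutting off between $d_0$ and $2d_0$, we get for $\rho<d_0$ a smooth field $Y_{p,\rho}$ with
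$$\kappa(Y_{p,\rho})\le C\rho^{n-2}-c\,{\bf 1}_{B_\rho(p)},$$
where $c$ and $C$ depend only on $(M,g)$. Cover $S$ by finitely many balls $B_{\rho_j}(p_j)$ with $\sum\rho_j^{n-2}$ sufficiently small. Let $N'$ be their union, and let $Y=c^{-1}e^{n+1}\sum_jY_{p_j,\rho_j}$.
\end{proof}

Apply the lemma with $\eta=a/(16\Lambda)$ and choose open sets
$$S\subset N\Subset N_2\Subset N_3\Subset N'.$$
This defines $N$. If $S$ is empty, these sets are empty and $Y=0$. Let $t(x)\in[0,w]$ be a continuous function of $\mu_{\bar u_x}(N')$ that vanishes when this number is at most $a/8$ and equals $w$ when it is at least $a/4$. The sweepout $u^0_x=\bar u_x\circ F_{t(x)}^{-1}$ has $|u^0_x|\le1$, and for small $w$
\begin{equation}\label{flow}
E_\e(u^0_x,\varphi)\le E_\e(\bar u_x,\varphi)-\frac a{32}\,t(x).
\end{equation}

Suppose that $x$ satisfies \eqref{excess}. If $\mu_{u_x}(M)-\mu_{\bar u_x}(M)\ge a/8$ or $\mu_{\bar u_x}(N')\ge a/4$, then \eqref{truncate} and \eqref{flow} give
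\begin{equation}\label{early}
E_\e(u^0_x,\varphi)\le E_\e(u_x,\varphi)-aw/32.
\end{equation}
Otherwise $\mu_{\bar u_x}(M\setminus N')\ge\HH^n(Z)+5a/8$. The flow moves points by $O(w)$ and distorts the energy measure by a factor $1+O(w)$. In this second case $u=u^0_x$ therefore satisfies, for some $Z\in\mathcal O$,
\begin{equation}\label{excess2}
\mu_u(M)\le2\Lambda,\quad\mu_u(M\setminus N_3)\ge\HH^n(Z)+\frac a2,\quad\int_{M\setminus N_2}d_Z^2\,d\mu_u\le C_2w^2.
\end{equation}

\subsection{Second construction:} Next we cancel sheets in one chart. Fix $\rho$ as in Definition \ref{flat} for our $\delta$, with $10n\rho<{\rm dist}(N_2,M\setminus N_3)$. A {\it frame} is a chart $\Psi$ as in that definition together with two signs $\sigma_+,\sigma_-\in\{-1,1\}$. We work in the coordinates $(y,z)$ of $\Psi$.

Let $D_j$ be those cubes of a grid of side $r$ that are contained in $[-\rho/2,\rho/2]^n$. Let $y_j$ be their centers and $Q_j=D_j\times[-h,h]$. Define
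\begin{align*}
T_j(u)&=\sum_\pm\int_{D_j}\ \sup_{h\le\pm z\le\rho}|u(y,z)-\sigma_\pm|\,dy,\\
G_j(u)&=(1-\theta)\mu_u(Q_j)-(1+\theta)r^n-C_1T_j(u),
\end{align*}
where $C_1=C_1(n,\theta)$ is fixed in the next proof. We think of $G_j$ as the gain from replacing $u$ in $Q_j$ by at most one sheet. Define also
$${\bf d}(u,\hat u)=|\mu_u-\mu_{\hat u}|(M)+\|u-\hat u\|_{L^1}.$$
For fixed $\e$, the functions $T_j$, $G_j$ and ${\bf d}$ are continuous on $H^1$.

\subsection{Lemma}\label{cancel}{\em Fix a frame. Let $B$ be a finite complex of dimension at most $k$, let $B_0,B_1\subset B$ be disjoint closed sets, and let $x\mapsto u_x\in H^1$ be continuous on $B$ with $|u_x|\le1$. There are a continuous family $\tilde u_x$, with $|\tilde u_x|\le1$ and $\tilde u_x=u_x$ for $x\in B_0$, and numbers $R(x)\ge0$, such that:
\begin{itemize}
\item[(a)] $E_\e(\tilde u_x,\varphi)\le E_\e(u_x,\varphi)-\frac\theta2R(x)+Cr^n$ whenever $\|\varphi\|_{C^0}\le\delta$;
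\item[(b)] ${\bf d}(\tilde u_x,u_x)\le2R(x)+Cr$;
\item[(c)] $R(x)\ge\sum_jG_j(u_x)_+-Cr$ for $x\in B_1$.
\end{itemize}
The constant $C$ does not depend on the frame, on $B$ or on the family.}

\begin{proof}
By Lemma \ref{general.position} there are continuous functions $t_j:B\to[0,1]$ with
$$t_j=0\ \text{ on }B_0\cup\{G_j(u_x)\le0\},\qquad t_j=1\ \text{ on }B_1\cap\{G_j(u_x)\ge r^{n+1}\},$$
such that at each $x$ at most $k$ of them lie in $(0,1)$.

Fix an odd Lipschitz function $q:\R\to[-1,1]$, equal to $1$ near $+\infty$, with $\int(\frac12q'^2+W(q))\le1+\theta/4$. Let $v=\sigma_+$ if $\sigma_+=\sigma_-$, and $v=\sigma_+q(z/\e)$ otherwise. For small $\e$ we have $v=\sigma_\pm$ where $\pm z\ge h$. Moreover
$$\mu_v(Q_j)\le(1+\theta/4)^2r^n\le(1+3\theta/4)r^n.$$
Omitting $x$ from the notation, put $l_j=t_jr/2-3(1-t_j)\e$ and
$$\tau_j=\e^{-1}\max\{0,\ |z|-h,\ |y-y_j|_\infty-l_j\},\qquad\tau=\min_j\tau_j.$$
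In the chart define
$$\tilde u=\max\{v-\tau,\ \min\{u,\ v+\tau\}\}.$$
This function lies between $u$ and $v$, and it equals $u$ where $\tau\ge2$. So it extends by $u$ to all of $M$, and $\|\tilde u-u\|_{L^1}\le Ch$. It depends continuously on $x$, because maximum and minimum are continuous operations on $H^1$. If $t_j=0$ then $\tau_j\ge3$, so $\tilde u=u$ for $x\in B_0$.

Let $\Omega=\{\tau\le|u-v|\}$ and $R=\mu_u(\Omega)$. The measures $\mu_{\tilde u}$ and $\mu_u$ agree outside $\Omega$. If $t_j=1$ then $Q_j\subset\Omega$, so
$$R\ge\sum_{t_j=1}\mu_u(Q_j).$$
This proves (c), since there are at most $Cr^{-n}$ cubes.

On $\Omega$ we have $\tilde u=v\pm\tau$. Thus the density of $\mu_{\tilde u}$ with respect to $dy\,dz$ is at most $C_1/\e$ almost everywhere on $\Omega$; this defines $C_1$. At each point of $\Omega$ we have $\tau=\tau_j\le 2$ for some $j$ with $t_j>0$. For a given $j$ there are three kinds of such points.
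\begin{itemize}
\item Points with $\tau_j=0$. They lie in $Q_j$, and $\tilde u=v$ there.
\item Points with $\tau_j>0$ and $|y-y_j|_\infty\le l_j$. They satisfy $0<|z|-h\le\e|u-\sigma_\pm|$, so their volume is at most $\e T_j(u)$.
\item Points with $l_j<|y-y_j|_\infty\le l_j+2\e$ and $|z|\le h+2\e$. Their volume is at most $C\e hr^{n-1}$.
\end{itemize}
Since $h\ll r$, the index $j$ contributes at most $(1+\theta)r^n+C_1T_j(u)$ to $\mu_{\tilde u}(\Omega)$. This is always at most $Cr^n$. If $t_j=1$ then $G_j(u)>0$, and so it is at most $(1-\theta)\mu_u(Q_j)$. At most $k$ indices have $0<t_j<1$, hence
$$\mu_{\tilde u}(\Omega)\le(1-\theta)R+Cr^n.$$
This gives (b). It also gives (a), because
$$E_\e(\tilde u,\varphi)-E_\e(u,\varphi)\le(1+\theta/4)\mu_{\tilde u}(\Omega)-(1-\theta/4)R.\qedhere$$
\end{proof}

\subsection{Third construction:} We now choose the frames. A frame must remain useful after other cancellations have changed the slice a little.

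\subsection{Lemma}\label{frame}{\em There is $c>0$ such that, if $|u|\le1$ and $u$ satisfies \eqref{excess2} for some $Z\in\mathcal O$, then some frame has
$$\sum_jG_j(\hat u)_+\ge c\qquad\text{for all }\hat u\text{ with }|\hat u|\le1\text{ and }{\bf d}(\hat u,u)\le c.$$}

\begin{proof}
Fix smooth functions $\pi_1,\dots,\pi_m\ge0$ whose sum is at most one and equals one on $M\setminus N_3$. We require their supports to meet $M\setminus N_3$ and to have diameter less than $\rho/100$. By \eqref{excess2},
$$(1-\theta)\mu_u(M\setminus N_3)-(1+2\theta)\HH^n(Z)\ge\frac a2-6\theta\Lambda=\frac a8.$$
So one of these functions, call it $\pi$, satisfies
\begin{equation}\label{local.excess}
(1-\theta)\int\pi\,d\mu_u-(1+2\theta)\int_Z\pi\,d\HH^n\ge\frac a{8m}.
\end{equation}
By \eqref{local.excess} and the last inequality of \eqref{excess2}, there is $p\in Z$ within distance $Cw$ of ${\rm spt}\,\pi$. Let $\Psi$ be the chart at $p$. Its image avoids $N_2$, and ${\rm spt}\,\pi\subset\Psi([-\rho/4,\rho/4]^{n+1})$. On the sets $P_\pm=\{h\le\pm z\le\rho\}$ we have $d_Z\ge h/2$, so
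\begin{equation}\label{outside}
\mu_u(P_+\cup P_-)\le Cw^2/h^2=o(1).
\end{equation}
Consequently
\begin{align*}
\int\pi\,d\mu_u&\le\sum_j\pi(y_j,0)\mu_u(Q_j)+o(1),\\
\int_Z\pi\,d\HH^n&\ge e^{-n\delta}\sum_j\pi(y_j,0)r^n-o(1).
\end{align*}
We have $(1+2\theta)e^{-n\delta}\ge1+\theta$ and $0\le\pi\le1$. Hence \eqref{local.excess} implies, for every $\hat u$,
\begin{equation}\label{sum.gain}
\sum_j\big((1-\theta)\mu_{\hat u}(Q_j)-(1+\theta)r^n\big)_+\ge\frac a{8m}-{\bf d}(\hat u,u)-o(1).
\end{equation}

It remains to choose the signs. Let $\Theta(t)=\int_0^t\sqrt{2W}$, so that $|\nabla\Theta(u)|\,dv_g\le\mu_u$. By \eqref{outside} and the Poincar\'e inequality, $\Theta(u)$ is within $o(1)$ of a constant in $L^1(P_\pm)$, and so is $u$. Since $\int W(u)\le2\e\Lambda$, there are signs $\sigma_\pm$ with $\|u-\sigma_\pm\|_{L^1(P_\pm)}=o(1)$.

For $|t|\le1$ we have $|t-\sigma_\pm|^2\le C|\Theta(t)-\Theta(\sigma_\pm)|$. Thus, on almost every vertical segment of $P_\pm$,
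$$\sup_z|\hat u-\sigma_\pm|^2\le C\int\big(|\hat u-\sigma_\pm|+|\partial_z\Theta(\hat u)|\big)dz.$$
Integrating in $y$ and using the Cauchy--Schwarz inequality, we get
$$\sum_jT_j(\hat u)\le C\big({\bf d}(\hat u,u)+o(1)\big)^{1/2}.$$
Together with \eqref{sum.gain}, this proves the lemma for $c$ small.
\end{proof}

\subsection{Final construction:} Let $A\subset\tilde X$ be the set of $x$ for which $u_x^0$ satisfies \eqref{excess2} with some $Z\in\mathcal O$. It is invariant under the deck transformation. Let $c$ be as in Lemma \ref{frame}. Subdivide $X$ so finely that each closed vertex star has two disjoint lifts, and that ${\bf d}(u^0_x,u^0_{x'})\le c/2$ whenever $x,x'$ lie in the same lift. Let $b_e$ be the barycentric coordinate of the vertex $e$.

For every vertex $e$ whose star has lifts that meet $A$, choose one lift $B$, a point $x_e\in A\cap B$, and the frame that Lemma \ref{frame} gives for $u^0_{x_e}$. Starting from $u^0$, go through these vertices in any order. At the step of $e$, apply Lemma \ref{cancel} to the current sweepout on $B$, with this frame and with
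$$B_0=\{b_e=0\},\qquad B_1=\{b_e\ge1/(k+1)\}.$$
Extend the change to the other lift by oddness. Let $u'$ be the final result.

A parameter $x$ is affected only by the at most $k+1$ steps with $b_e(x)>0$. Let $R^*(x)$ be the sum of the numbers $R$ over those steps. By Lemma \ref{cancel} (a),
\begin{equation}\label{total}
E_\e(u'_x,\varphi)\le E_\e(u^0_x,\varphi)-\frac\theta2R^*(x)+Cr^n.
\end{equation}
With \eqref{truncate} and \eqref{flow} this proves (i). It also shows that $u'_x\ne0$ for small $\e$, so $u'$ is a sweepout.

We claim that $R^*(x)\ge c/8$ for $x\in A$. Take a vertex with $b_e(x)\ge1/(k+1)$; by oddness we may assume that $x$ is in the chosen lift. Suppose $R^*(x)<c/8$. By Lemma \ref{cancel} (b), just before the step of $e$ the slice at $x$ is within ${\bf d}$-distance $c/4+Cr\le c/2$ of $u^0_x$, hence within $c$ of $u^0_{x_e}$. By Lemmas \ref{frame} and \ref{cancel} (c), that step has $R(x)\ge c-Cr$. This is a contradiction.

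A parameter satisfying \eqref{excess} either satisfies \eqref{early} or belongs to $A$. In both cases (ii) follows from \eqref{total} when $w$ is small.
\end{proof}

\section{Multiplicity one}\label{multiplicity}

We start with the approximation theorem, restated in the notation of Section \ref{notation}.

\subsection*{Theorem \ref{theorem2}}{\em Let $n\ge3$, let $\ell\ge5$ be an integer, and let $\delta>0$ be sufficiently small. There are a smooth $\psi$ with $\|\psi\|_{C^\ell}<\delta$ and a $g_\psi$-minimal boundary $\Sigma$ of index at most $k$ such that
$$e^{-(n+1)\delta}\LL(0)\le{\rm area}_{g_\psi}(\Sigma)\le\LL(\psi).$$}

\begin{proof}
Put $L_0=\LL(0)$, $a=\min\{a_0,L_0\}/4$ and $\Lambda=2L_0$. We require $\delta$ to be smaller than the constant of the Deformation Theorem and to satisfy
\begin{equation}\label{delta}
(e^{(2n+2)\delta}-1)L_0<a.
\end{equation}
Suppose that the conclusion fails.

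Let $\mathcal D$ be the set of all $Z$ with $\HH^n(Z)\le L_0-3a$ that are $g_\varphi$-minimal hypersurfaces of index at most $k$, for some $\varphi$ in the $C^4$-closure of $\{\|\varphi\|_{C^\ell}<\delta\}$. By Theorem \ref{compactness}, $\mathcal D$ is compact in the Hausdorff distance.

A nonempty convex set $\K\subset C^\ell(M)$ is {\it small} if $\sup_\K\|\varphi\|_{C^\ell}<\delta$. Then
$$e^{-(n+1)\delta}L_0\le L(\K)\le e^{(n+1)\delta}L_0.$$
A {\it penalty} is a nonempty bounded convex set $\F\subset C^\ell(M)$ of nonnegative functions. It {\it vanishes on} $\mathcal Y\subset\mathcal D$ if for each $Z\in\mathcal Y$ some $f\in\F$ is zero on $Z$. A closed set $\mathcal Y\subset\mathcal D$ is {\it sufficient} if
\begin{equation}\label{sufficient}
\liminf_{s\downarrow0}\frac{L(\K+s\F)-L(\K)}s=0
\end{equation}
for every small $\K$ and every penalty $\F$ that vanishes on $\mathcal Y$.

The function $s\mapsto L(\K+s\F)$ is nondecreasing and locally Lipschitz. For $s$ near zero the set $\K+s\F$ is small, and by convexity $\K+(s+t)\F=(\K+s\F)+t\F$. So, if $\mathcal Y$ is sufficient, the derivative vanishes almost everywhere near zero, and \eqref{sufficient} improves to
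\begin{equation}\label{constant}
L(\K+s\F)=L(\K)\qquad\text{for all sufficiently small }s>0.
\end{equation}
The empty set is not sufficient, because $\F=\{1\}$ gives $L(\K+s\F)\ge e^{(n-1)s}L(\K)$.
\medskip

\noindent{\bf Claim 1:} {\em $\mathcal D$ is sufficient.}
\medskip

Let $\K$ be small and let $\F$ vanish on $\mathcal D$. Choose $s_2>0$ with
$$\sup_\K\|\varphi\|_{C^\ell}+s_2\sup_\F\|f\|_{C^\ell}<\delta,$$
and let $0<s_1<s_2$. For small $\eta>0$ take finite $\eta$-nets of $\K$ and $\F$ in $C^0$, and approximate their elements within $\eta$ in $C^\ell$ by smooth functions, nonnegative in the case of $\F$. The resulting convex hulls $\K',\F'$ are within $2\eta$ of $\K,\F$ in the $C^0$ Hausdorff distance, and $\K'+s\F'$ is small for $s\le s_2$.

Let $\psi$ and $V$ be given by Theorem \ref{minmax.theorem} for $\K',\F'$. By \eqref{below}, the $g_\psi$-mass of $V$ lies between $e^{-(n+1)\delta}L_0$ and $\LL(\psi)$. Since we assume that the theorem fails, $V$ does not have multiplicity one. Its $g$-mass is at most $L_0+a$ by \eqref{delta}, so Lemma \ref{gap} gives ${\rm spt}\,V\in\mathcal D$. Hence some $f\in\F'$ is at most $2\eta$ on ${\rm spt}\,V$, and
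$$L(\K'+s_2\F')-L(\K'+s_1\F')\le2(n+1)\Lambda s_2\eta.$$
Letting $\eta\to0$ and then $s_1\to0$, we find $L(\K+s_2\F)=L(\K)$.
\medskip

\noindent{\bf Claim 2:} {\em The intersection $\mathcal Y$ of a nonempty chain of sufficient sets is sufficient.}
\medskip

Let $\K$ be small, let $\F$ vanish on $\mathcal Y$, and let $\eta>0$. Take a smooth function $\vartheta\ge0$ with $\vartheta=0$ on $[0,\eta]$ and $\vartheta(t)\ge t-2\eta$. The convex hull $\F_\eta$ of $\{\vartheta\circ f:f\in\F\}$ is a penalty. It vanishes on
$$\{Z\in\mathcal D:\ \max_Zf<\eta\text{ for some }f\in\F\}.$$
This is an open neighborhood of $\mathcal Y$, so by compactness it contains a member of the chain. Each element of $\F_\eta$ is at least $f-2\eta$ for some $f\in\F$. By \eqref{constant}, for small $s$,
$$L(\K+s\F)\le e^{2(n+1)\eta s}L(\K+s\F_\eta)=e^{2(n+1)\eta s}L(\K).$$
Since $\eta$ is arbitrary, \eqref{sufficient} follows.
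\medskip

\noindent{\bf Claim 3:} {\em Every nonempty sufficient set $\mathcal Y$ has a proper sufficient subset.}
\medskip

Choose $\Sigma\in\mathcal Y$ with $\HH^n(\Sigma)>\sup_{Z\in\mathcal Y}\HH^n(Z)-a_0$. Let $N$ be given by the Deformation Theorem for the singular set of $\Sigma$, and fix a cover as in Subsection \ref{wells}. By Theorem \ref{compactness} and Lemma \ref{gap}, a sequence in $\mathcal Y$ that converges to $\Sigma$ does so with multiplicity one, and hence graphically on the regular part. So $\Sigma$ has an open neighborhood $\mathcal O$ in $\mathcal Y$ all of whose elements are parallel to $\Sigma$. By \eqref{schauder} with $m=\ell-1/2$, the family $\mathcal O$ is uniformly flat outside $N$, and the convex hull $\mathcal W$ of $\{f_Z:Z\in\mathcal O\}$ is bounded in $C^\ell$.

We show that $\mathcal Y\setminus\mathcal O$ is sufficient. Let $\K$ be small, put $L=L(\K)$, and let $\F$ vanish on $\mathcal Y\setminus\mathcal O$. The convex hull $\F^*$ of $\F\cup\mathcal W$ is a penalty that vanishes on $\mathcal Y$. By \eqref{constant} we can fix $b>0$ such that $\K+s\F^*$ is small for $s\le b$ and $L(\K+b\F^*)=L$.

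Fix $2<\beta<n$. Let $w$ be small, and then let $\e$ be small. There is a sweepout $u$ such that for each $x$ we can find $\varphi\in\K$, $f\in\F$, $f^*\in\mathcal W$ and $\lambda\in[0,1]$ with
\begin{equation}\label{near.optimal}
E_\e\big(u_x,\ \varphi+b(1-\lambda)f+b\lambda f^*\big)\le L+w^\beta.
\end{equation}
By \eqref{delta} we have $\mu_{u_x}(M)\le\Lambda$. Let $u'$ be given by the Deformation Theorem. We assert that if $t=cw^2$, with $c>0$ small and independent of $w$, $\e$ and $x$, then
\begin{equation}\label{goal}
E_\e(u'_x,\varphi+tf)\le L+2w^\beta.
\end{equation}

If $\lambda\le1/2$, then $t\le b(1-\lambda)$, and \eqref{goal} follows from \eqref{near.optimal} and part (i) of the Deformation Theorem. If $\lambda>1/2$, then \eqref{monotone} gives
$$E_\e(u_x,\varphi)+\frac b2\int f^*d\mu_{u_x}\le L+w^\beta,$$
and there are three cases.
\begin{itemize}
\item If $\int f^*d\mu_{u_x}\ge w^2$, then $E_\e(u'_x,\varphi)\le L+2w^\beta-bw^2/2$ by (i).
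\item If $\mu_{u_x}(M)\le L_0-2a$, then $E_\e(u'_x,\varphi)\le L-a+w^\beta$ by \eqref{delta} and (i).
\item Otherwise $\int f_Z\,d\mu_{u_x}<w^2$ for some $Z\in\mathcal O$, and $\mu_{u_x}(M)\ge\HH^n(Z)+a$. By \eqref{well}, condition \eqref{excess} holds. Then $E_\e(u'_x,\varphi)\le L+w^\beta-w^{3/2}$ by (ii).
\end{itemize}
In each case $E_\e(u'_x,\varphi)\le L-bw^2/4$. Adding $tf$ to $\varphi$ raises the energy by at most $Ct$, which proves \eqref{goal}.

Letting $\e\to0$ we get $L(\K+cw^2\F)\le L+2w^\beta$ for all small $w$. Since $\beta>2$, this gives \eqref{sufficient} and proves Claim 3.
\medskip

By Claims 1 and 2 and Zorn's lemma there is a minimal sufficient set. It is nonempty, which contradicts Claim 3.
\end{proof}

The statement in the Introduction follows by letting $\ell\to\infty$ and $\delta\to0$. We can now make the area equal to the width.

\subsection*{Theorem \ref{theorem1}}{\em Let $n\ge5$. Every neighborhood of zero in $C^\infty(M)$ contains a function $\psi$ such that $g_\psi$ has a minimal boundary of area $\LL(\psi)$ and index at most $k$.}

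\begin{proof}
Let $\varphi_0$ and $\nu$ be given by Proposition \ref{touching}, with $\varphi_0$ in the interior of the neighborhood. We take $g_{\varphi_0}$ as the new background metric; this affects wells only through the constant $C_0$. It is then enough to find arbitrarily small $\psi$ as in the statement. Put $L_0=\LL(0)$.

Theorem \ref{theorem2} gives $\psi_i\to0$ in $C^\infty$ and $g_{\psi_i}$-minimal boundaries $\Sigma_i$ of index at most $k$, whose areas satisfy $A_i\le\LL(\psi_i)$ and $A_i\to L_0$. Let $V$ and $\Sigma$ be limits given by Theorem \ref{compactness}. The mass of $V$ is $L_0$.
\medskip

\noindent{\bf Case 1:} {\em $\nu$ is not supported in $\Sigma$.}
\medskip

There is a smooth $f$, supported away from $\Sigma$, with $\int f\,d\nu<0$. By Proposition \ref{touching} (i), $\LL(sf)<L_0$ for all small $s>0$. Fix such an $s$. For large $i$ we have
$$\LL(\psi_i+sf)<A_i\le\LL(\psi_i).$$
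By continuity, $\LL(\psi_i+s_if)=A_i$ for some $s_i\in[0,s]$. For large $i$ the function $f$ vanishes near $\Sigma_i$. So $\Sigma_i$ is still a minimal boundary for $\psi=\psi_i+s_if$, with the same area and index. Since $s$ can be taken arbitrarily small and $i$ arbitrarily large, we are done.
\medskip

\noindent{\bf Case 2:} {\em $\nu$ is supported in $\Sigma$.}
\medskip

We show that $V=|\Sigma|$. Then $\Sigma$ is a minimal boundary, and we can take $\psi=0$.

Suppose not, and let $a=\min\{a_0,L_0\}/4$ and $\Lambda=2L_0$. By Lemma \ref{gap}, $\HH^n(\Sigma)\le L_0-4a$. Let $N$ be given by the Deformation Theorem for the singular set of $\Sigma$, and let $f=f_\Sigma$ be a corresponding well. Then $\int f\,d\nu=0$. By Proposition \ref{touching} (ii) there is $C_3>0$ with
$$\LL(sf)\le L_0+C_3s^2\qquad\text{for small }s>0.$$
For small $\e$, Theorem \ref{comparison} and \eqref{monotone} give a sweepout with
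$$E_\e(u_x,0)+s\int f\,d\mu_{u_x}\le L_0+2C_3s^2\qquad\text{for all }x.$$

Since $n\ge5$ we can choose $4<\beta<n$. Apply the Deformation Theorem with $\mathcal O=\{\Sigma\}$ and $w^2=4C_3s$, so that $w^\beta=o(s^2)$.
\begin{itemize}
\item If $\int f\,d\mu_{u_x}\ge w^2$, then $E_\e(u'_x,0)\le L_0-2C_3s^2+w^\beta$.
\item If $\mu_{u_x}(M)\le L_0-a$, then $E_\e(u'_x,0)\le L_0-a+w^\beta$.
\item Otherwise \eqref{excess} holds, and $E_\e(u'_x,0)\le L_0+2C_3s^2-w^{3/2}$.
\end{itemize}
For a fixed small $s$ we conclude that $c_\e(\{0\})\le L_0-C_3s^2$ for all small $\e$. This contradicts Theorem \ref{comparison}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1}]
By White \cite{white}, for a residual set of metrics no closed immersed minimal hypersurface has a nontrivial Jacobi field. When $n+1=8$, Li and Wang \cite{li-wang} prove that for a residual set of metrics every locally stable minimal hypersurface is smooth; this includes those of finite index. Let $g$ have these properties. Theorems \ref{theorem2} and \ref{compactness} give a limit $V$ of minimal boundaries $\Sigma_i$, whose mass is the width and whose support is smooth and has index at most $k$.

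Suppose that a component $\Gamma$ has multiplicity at least two. After passing to a double cover of a tubular neighborhood, we may assume that it is two-sided. Away from finitely many points, $\Sigma_i$ is then a union of ordered graphs over $\Gamma$. We follow Sharp \cite[proof of Theorem 2.3, and Theorem A.6]{sharp}. The normalized difference of the top and bottom graphs converges to a positive Jacobi field away from those points. It is bounded near them, by comparison with local foliations by $g_i$-minimal graphs. This comparison uses only the maximum principle, which also holds for singular $\Sigma_i$ \cite{solomon-white}. The Jacobi field thus extends to all of $\Gamma$, contrary to the choice of $g$.

Hence $V$ has multiplicity one, and its support is a minimal boundary.
\end{proof}

\appendix

\section{Two auxiliary results}

The first is a classical fact of dimension theory, due to Eilenberg and Otto.

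\subsection{Lemma}\label{general.position}{\em Let $B$ be a finite complex of dimension at most $k$, and let $(A_j^0,A_j^1)$ be finitely many pairs of disjoint closed subsets. There are continuous functions $t_j:B\to[0,1]$, equal to $0$ on $A_j^0$ and to $1$ on $A_j^1$, such that at each point at most $k$ of them lie in $(0,1)$.}

\begin{proof}
Choose piecewise linear functions $p_j$, negative on $A_j^0$ and positive on $A_j^1$. Any $k+1$ of them map $B$ onto a null set of $\R^{k+1}$. After adding small constants, we may therefore assume that no $k+1$ of them have a common zero. By compactness, for small $\eta>0$ at most $k$ of them satisfy $|p_j|<\eta$ at any point, and $p_j\ge\eta$ on $A_j^1$. Take $t_j=\min\{1,\max\{0,p_j/\eta\}\}$.
\end{proof}

The second provides the touching point. It must be smooth, and the wells of its own minimal hypersurfaces must be admissible directions. We arrange both by using the gain of a derivative in \eqref{schauder}.

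\subsection{Proposition}\label{touching}{\em Every neighborhood of zero in $C^\infty(M)$ contains a function $\varphi_0$ for which there is a finite signed Radon measure $\nu$ with the following properties:
\begin{itemize}
\item[(i)] for every smooth $f$, as $s\downarrow0$,
$$\LL(\varphi_0+sf)\le\LL(\varphi_0)+s\int f\,d\nu+o(s);$$
\item[(ii)] if $f=f_\Sigma$ is a well of a $g_{\varphi_0}$-minimal hypersurface $\Sigma$, then $o(s)$ can be replaced by $O(s^2)$.
\end{itemize}}

\begin{proof}
Fix an even integer $q>4(n+1)$, and let $\|\varphi\|_j=\|(1-\Delta)^{j/4}\varphi\|_{L^q}$ be the Sobolev norm of order $j/2$. The Sobolev and H\"older embeddings give
$$C_j^{-1}\|\varphi\|_{C^{j/2-1/4}}\le\|\varphi\|_j\le C_j\|\varphi\|_{C^{j/2+1/4}}.$$
Choose $j_0\ge5$ and $R_{j_0}>0$ so that the smooth functions with $\|\varphi\|_{j_0}\le R_{j_0}$ lie in the given neighborhood. Fix smooth functions $\phi_1,\phi_2,\dots$ that are dense in $C^0(M)$.

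Suppose that $R_j$ has been chosen. Consider, for $\alpha\le j$, the functions $\phi_\alpha$, $\chi_\alpha$ and $\chi_\alpha(z-v)^2$, where $v$ is any graph as in \eqref{schauder} for a smooth $\varphi$ with $\|\varphi\|_j\le R_j$. By \eqref{schauder} with $m=j/2-1/4$, they are bounded in $C^{(j+1)/2+1/4}$. So we can choose $R_{j+1}$ such that all of them satisfy $\|\cdot\|_{j+1}\le2^{-j}R_{j+1}$. Define on $C^\infty(M)$
$$P(\varphi)=\sum_{j\ge j_0}\big(\|\varphi\|_j/R_j\big)^q.$$
The set $\mathcal B=\{P<\infty\}$ is a vector space, and it is dense in $C^0(M)$. By construction, if $P(\varphi)\le1$ then $\mathcal B$ contains every well $f_\Sigma$ of a $g_\varphi$-minimal hypersurface.

The function $P$ is lower semicontinuous, and $\{P\le1\}$ is compact in $C^\infty(M)$. Let $K$ be the maximum of $\LL$ on this set, and let $\varphi_0$ maximize $\LL-KP$ on it. The maximum is at least $\LL(0)>0$, so $P(\varphi_0)<1$.

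For $f\in\mathcal B$, the function $s\mapsto P(\varphi_0+sf)$ is a pointwise convergent sum of polynomials of degree at most $q$. Hence it is a polynomial, and it can be differentiated term by term. Thus $\nu(f)=K\frac d{ds}P(\varphi_0+sf)|_{s=0}$ is linear in $f$, and maximality gives
$$\LL(\varphi_0+sf)\le\LL(\varphi_0)+s\,\nu(f)+O(s^2)\qquad\text{as }s\to0.$$
Comparing with \eqref{lipschitz} for both signs of $s$, we get $|\nu(f)|\le n\LL(\varphi_0)\|f\|_{C^0}$. So $\nu$ extends to a signed Radon measure, and (ii) holds. Statement (i) follows from \eqref{lipschitz} by approximating $f$ uniformly by elements of $\mathcal B$.
\end{proof}

\end{document}
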